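\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bd}{\partial}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\sm}{\smallsetminus}

\title{Exotic orientable surfaces in the 4-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many closed, connected, orientable surfaces in the
standard 4-sphere which are topologically isotopic, but no two of which are
smoothly isotopic. There are such families in every sufficiently large genus,
and in every closed connected oriented 4-manifold.

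The main step is to surround a given 2-complex by a surface, built from one
tangle in each tetrahedron of a triangulation, so that the universal cover of
the complement is under control. We then twist along a torus in the 2-complex.
Freedman's theorem shows that the twisting is topologically trivial. The
adjunction inequality, applied in the universal cover, shows that it is
smoothly nontrivial.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Khovanov homology \cite{Kh} is functorial: an oriented surface in
$\R^3\times I$ induces a map between the homologies of the links at its ends,
and this map depends only on the smooth isotopy class of the surface. This was
proved up to sign in \cite{Ja,BN}, and Clark, Morrison and Walker \cite{CMW}
removed the sign. One reason for wanting such a theorem, going back to
\cite{Kh}, is that it produces an invariant of closed oriented surfaces in
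4-space. One might hope that it sees the smooth structure.

Call two smooth surfaces an \emph{exotic pair} if they are ambiently isotopic
through homeomorphisms but not through diffeomorphisms. For surfaces with
boundary, Khovanov homology does detect exotic pairs \cite{HS}. For closed
connected surfaces, however, the invariant depends only on the genus
\cite{Ra,Ta}. That leaves the question of whether there was anything to see.
Does $S^4$ contain an exotic pair of closed orientable surfaces?

In this paper we show that it does.

The difficulty is that the complement of a surface in $S^4$ has zero
intersection form, which gives the usual tools very little to work with. Its
universal cover has more room. We'll find a 2-complex in $S^4$ whose
neighbourhood $W$ can be modified in infinitely many ways without changing
$S^4$. The modifications are topologically trivial, but they change the genera
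of surfaces in the universal cover $\wt W$. We'll then put a surface in the
complement of $W$ so that this change remains visible in the universal cover of
the surface's complement.

\begin{thm}\label{thm:sphere}
For every sufficiently large $g$ there are infinitely many smooth, closed,
connected, orientable surfaces of genus $g$ in $S^4$ which are all
topologically ambiently isotopic, and no two of which are smoothly isotopic.
In fact, no two of their complements have diffeomorphic universal covers.
\end{thm}

\begin{thm}\label{thm:any}
The same holds with $S^4$ replaced by any closed connected oriented smooth
4-manifold $X$, with the bound on $g$ depending on $X$.
\end{thm}

The two theorems have the same proof. We state the first separately because it
is the case of real interest.

Exotic \emph{nonorientable} surfaces in $S^4$ go back to Finashin, Kreck and
Viro \cite{FKV}, and Miyazawa \cite{Mi} has found exotic projective planes.
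Orientable examples are known in many 4-manifolds with $b_2>0$, for instance
\cite{FS,HoS}, and among surfaces with boundary in $B^4$ \cite{JMZ,Ha,HS}. We
know of no closed orientable example in $S^4$ in the literature. Our 4-sphere
is the standard one, and we make no use of the recently announced exotic
homotopy spheres discussed in \cite{AP}. The genus of our examples is large
and their knot groups are not cyclic; see \S\ref{ssec:limits}.

The way of surrounding $W$ has nothing to do with our particular choice of
$W$, and it gives a general statement.

\begin{thm}\label{thm:isolate}
Let $X$ be a closed connected oriented 4-manifold, and let $W\subset X$ be a
regular neighbourhood of a finite connected 2-complex. For every sufficiently
large $g$ there is a closed connected orientable surface $F\subset X\sm W$ of
genus $g$ with these properties.
\begin{enumerate}
\item The map $\pi_1(W)\to\pi_1(X\sm F)$ is injective.
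\item Every closed surface in the universal cover of $X\sm F$ has a
neighbourhood which embeds, preserving orientation, in a connected sum of
finitely many copies of $\wt W$.
\end{enumerate}
\end{thm}

Several ideas in the proof come from elsewhere. The closest precedent is the
construction of exotic aspherical 4-manifolds by Davis, Hayden, Huang,
Ruberman and Sunukjian \cite{DHHRS}. They use the reflection trick \cite{Da} to
carry a genus bound from a manifold with boundary into the universal cover of
a closed manifold. Theorem \ref{thm:isolate} is a substitute for that trick
which stays inside $S^4$. Its simplex-by-simplex construction is in the spirit
of hyperbolization \cite{DJ}, and Iori and Piergallini \cite{IP} also cancel
singular points of a surface in mirror-image pairs. Using a Freedman disk to
undo a modification along a torus follows \cite{JMZ}. Separating infinitely
many smooth structures by the genera of generating sets follows
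\cite{Ya,AY,Go2}.

Here is the plan. Section \ref{sec:construction} builds $W$, its twisted
versions and the surface, and shows that the resulting surfaces are
topologically isotopic. Section \ref{sec:checking} examines the universal
covers and proves all three theorems. Section \ref{sec:ends} returns to
Khovanov homology and says what we have not done. Two routine lemmas are left
to the appendix.

\subsection*{Conventions}
Manifolds are smooth and oriented unless we say otherwise, and codimension zero
embeddings preserve orientation. We smooth corners without comment, and pass
freely between the smooth and PL categories. We write $\wt A$ for the universal
cover of $A$. The \emph{exterior} of a submanifold is the complement of an open
tubular neighbourhood.

\section{The construction}\label{sec:construction}

\subsection{Twisting along a torus}\label{ssec:twist}

Let $J\subset S^3$ be the connected sum of two copies of the positive untwisted
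Whitehead double of the right-handed trefoil. We need two facts about it.
\begin{itemize}
\item Its Alexander polynomial is 1. So it bounds a locally flat disk in $B^4$,
with a product neighbourhood inducing the Seifert framing
\cite[9.3, 11.7B]{FQ}.
\item It has a Legendrian representative with $\tb=3$. Each summand has one
with $\tb=1$ \cite{Ru,AM}, and $\tb(K\#K')=\tb(K)+\tb(K')+1$ \cite{EH}.
\end{itemize}

Write $S^4=B_+\cup(S^3\times[-1,1])\cup B_-$, where $S^3\times\{-1\}$ is the
oriented boundary of $B_+$. Let $T\subset S^3\times\{0\}$ be the boundary of a
tubular neighbourhood of $J$. Give it coordinates $(x,y)\in(\R/\Z)^2$ in which
the circles of constant $y$ are Seifert longitudes and the circles of constant
$x$ are meridians. The normal to $T$ in $S^3$ and the interval direction
identify a thin neighbourhood of $T$ with
\[ V=T\times D^2 . \]
Let $\theta\in\R/\Z$ be the angle in $D^2$, with $\theta=0$ pointing towards
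$B_+$. A linear circle in the 3-torus $\bd V$ is framed by its translates, and
we call this the \emph{linear framing}.

We add two things to $V$, both inside $S^4$.
\begin{itemize}
\item Let $B$ be the union of $B_+$ with a thickening of the annulus
$\{y=0\}\times[-1,0]$, stopping at $\bd V$. This is a 4-ball, glued to $V$
along a solid torus. The core of the solid torus is the circle
$a=\{y=0,\theta=0\}$ in $\bd V$, and is a copy of $J$ in $\bd B$. The linear
framing of $a$ matches the Seifert framing of $J$.
\item Let $\delta\subset T$ be the arc $x=0$, $\frac13\le y\le\frac23$, and let
$2D^2$ be a normal disk of twice the radius of $D^2$. The sphere
$S=\bd(\delta\times 2D^2)$ meets $V$ in two meridian disks. Let
$R\cong S^1\times D^2\times I$ be a thickening of the remaining annulus. It is
glued to $V$ along neighbourhoods of the two meridians. Both have the linear
framing, because $\bd/\bd x$ is everywhere normal to $S$.
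\end{itemize}
Put
\[ W=V\cup B\cup R. \]
This is a regular neighbourhood of a connected 2-complex, namely the union of
$T$, $S$ and a cone on a longitude of $T$.

For an integer $k$, define $W_k$ by cutting $T\times\frac12D^2$ out of $W$ and
gluing it back by
\[ \varphi_k(x,y,\theta)=(x+k\theta,\;y,\;\theta). \]
We still write $T$ for the core of the reglued piece. Using $\varphi_k$ on the
collar $V\sm(T\times\frac12D^2)$, we can identify the modified $V$ with
$T\times D^2$ again. In these coordinates $W_k=V\cup B\cup R$, where $B$ is
attached as before, and $R$ is attached with the linear framing along the
circles
\begin{equation}\label{eq:c}
c_y=\{(-k\theta,\,y,\,\theta):\theta\in\R/\Z\},\qquad y=\tfrac13,\tfrac23 .
\end{equation}

The next two lemmas say that this twisting changes very little. Both rest on
familiar properties of torus surgery; compare \cite{Mo,Iw}.

\begin{lem}\label{lem:standard}
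There is a 4-ball $D\subset S^4$ with $W$ in its interior such that, for every
$k$, the manifold $(D\sm W)\cup W_k$ is diffeomorphic to $D$ rel boundary.
\end{lem}

\begin{proof}
Frame $J\times\{0\}$ in $S^4$ by the Seifert framing and the interval
direction. A crossing change of $J$ is an isotopy in $S^4$. It changes the
framing by $\pm2$, which is trivial in $\pi_1(SO(3))$. So this framed circle is
isotopic to the zero-framed unknot. Hence a diffeomorphism of $S^4$ carries
$V$, with its coordinates, to the $V$ we would have obtained by starting from
the unknot.

For the unknot, $T$ bounds a second solid torus in $S^3$, in which the circles
of constant $y$ bound disks. A neighbourhood of the union of this solid torus
with $V$ is $S^1\times B^3$, with $y$ as the first coordinate. In it
$T=S^1\times O$ for an unknot $O\subset B^3$, and the circles of constant $y$
and $\theta$ are Seifert longitudes of $O$. Regluing by $\varphi_k$ is
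therefore the product of $S^1$ with $\pm1/k$ surgery on $O$. This gives back
$S^1\times B^3$ rel boundary.

If the neighbourhood is thin, its union with $W$ misses some ball in $S^4$.
Take $D$ to be the complementary ball.
\end{proof}

\begin{lem}\label{lem:homeo}
If $k$ is even, then $W_k$ is homeomorphic to $W$ rel boundary.
\end{lem}

\begin{proof}
Write $V=S^1\times Q$, where the first coordinate is $x$ and $Q$ is a solid
torus. The ball $B$ is attached along $S^1\times d$, for a disk
$d\subset\bd Q$. The locally flat disk for $J$ gives a topologically embedded
2-handle $D^2\times d\subset B$ attached along this same solid torus. Put
$V^+=V\cup(D^2\times d)$. It is enough to show that twisting does not change
$V^+$ rel boundary, as we can then extend by the identity.

Let $\gamma\subset Q$ be an oriented framed circle, or an oriented framed arc
with both ends inside $d$. Cut $S^1\times\gamma\times D^2$ out of $S^1\times Q$
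and glue it back, rotating the first factor by $k$ times the angle in $D^2$.
The result is a principal circle bundle over $Q$, trivialized over
$A=\bd Q\sm\operatorname{int}d$. Let $V^+_\gamma$ be its union with the
associated disk bundle over $d$. The trivialization identifies
$\bd V^+_\gamma$ with $\bd V^+$.

Such a bundle is determined, relative to the trivialization, by its Euler class
in $H^2(Q,A)\cong H_1(Q,d)$. Up to a sign convention this class is
$k[\gamma]$. So $V^+_\gamma$ depends, rel boundary, only on
$[\gamma]\in H_1(Q,d)$.

When $\gamma$ is the core of $Q$, the manifold $V^+_\gamma$ is the twisted
$V^+$. Replace the core by a homologous arc. Then $V^+_\gamma$ is obtained from
$V^+$ by regluing a neighbourhood $S^2\times D^2$ of the sphere
$(S^1\times\gamma)\cup(D^2\times\bd\gamma)$, using the loop of rotations of
$S^2$ which makes $k$ full turns. For even $k$ this loop is trivial in $SO(3)$.
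The regluing map therefore extends over $S^2\times D^2$, and
$V^+_\gamma\cong V^+$ rel boundary.
\end{proof}

\subsection{A surface in the handles}\label{ssec:handles}

In this subsection and the next two, $X$ is any closed connected 4-manifold and
$W\subset X$ is a regular neighbourhood of any finite connected 2-complex $P$.
We'll build the surface $F$ of Theorem \ref{thm:isolate}.

Triangulate $X$ with $P$ as a subcomplex, and let $K$ be the barycentric
subdivision. Colour each vertex of $K$ by the dimension of the simplex whose
barycentre it is. We use three features of $K$.
\begin{itemize}
\item Each 4-simplex has one vertex of each colour $0,\dots,4$. This identifies
it with a standard coloured simplex $\Delta$.
\item Each simplex meets $P$ in a single face, possibly empty, whose colours
lie in $\{0,1,2\}$.
\item The 4-simplices come in pairs $\rho,\rho'$ sharing their $0123$ face. The
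colour-preserving map $\rho\to\rho'$ fixes that face, and so reverses
orientation.
\end{itemize}

In each triangle of $\Delta$, mark two interior points and give them opposite
co-orientations. In each tetrahedron of $\Delta$, choose a co-oriented tangle
whose boundary is the eight marked points. In the tetrahedra $0123$ and $0124$,
choose also a second co-oriented tangle, whose boundary is the six marked
points not on the face $012$. These tangles exist because the signs of their
boundary points cancel.

We want each tangle exterior to be irreducible with incompressible boundary.
Myers \cite[Theorem 1.1]{My} shows that any proper 1-manifold in a 3-ball with
nonempty boundary can be homotoped, rel boundary, to have such an exterior.
Closed components are allowed.

Now copy these choices into $K$ using the colours. The triangles of $P$ get no
marked points, and every other triangle gets two. A tetrahedron $\tau$ gets a
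tangle $\beta_\tau$, which is the six-ended one if $\tau$ contains a triangle
of $P$ and the eight-ended one otherwise. The five tangles around a 4-simplex
$\rho$ form a co-oriented link $\ell_\rho\subset\bd\rho$. Paired simplices share
their $012$ face, so the colour-preserving map takes $\ell_\rho$ to
$\ell_{\rho'}$, with co-orientations.

The triangulation gives a handle decomposition of $X$, with a handle
$\sigma\times D^{4-j}$ for each $j$-simplex $\sigma$. By uniqueness of regular
neighbourhoods, we may take $W$ to be the union of the handles belonging to
simplices of $P$. Let $M_0$ be the union of all the handles of index at most 3.
Define a properly embedded co-oriented surface $G_0\subset M_0$ by taking
\begin{itemize}
\item nothing in the 0- and 1-handles,
\item $(\text{marked points})\times D^2$ in each 2-handle $\sigma\times D^2$, and
\item $\beta_\tau\times D^1$ in each 3-handle $\tau\times D^1$.
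\end{itemize}
It misses $W$. The boundary of $(M_0,G_0)$ consists of one copy of
$(\bd\rho,\ell_\rho)$ for each 4-simplex $\rho$.

\subsection{Closing up}\label{ssec:closing}

Glue the boundary components of $(M_0,G_0)$ together in pairs, by the
colour-preserving maps. These reverse the orientations of the 3-spheres and
preserve the co-orientations of the links. We get a closed oriented surface
$G_1$ in a closed oriented 4-manifold $M_1$.

If the surface is disconnected, remove standard ball pairs $(B^4,B^2)$ around
points on two different components, and glue the two resulting boundary pairs
in the same manner. Repeat until the surface is connected, and call the result
$(M_2,G_2)$. Since $X\sm W$ is connected,
\[ M_2\cong X\;\#\;n(S^1\times S^3) \]
for some $n$, with the connected sums taken away from $W$.

We can make the genus of $G_2$ larger by any amount $j$. Choose one tetrahedron
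$\tau$ of $K$ with colours $0123$, add $j$ closed components to $\beta_\tau$,
and apply Myers's theorem again. The only 4-simplices containing $\tau$ are
paired with each other by a map fixing $\tau$, so the links still match. As an
abstract surface, $G_1$ gains $j$ tori and is otherwise unchanged. Thus $G_2$
can have any sufficiently large genus.

\subsection{Removing the extra handles}\label{ssec:removing}

We must get from $M_2$ back to $X$ without collapsing the fundamental group of
the surface's complement. For this we use two copies of the spun trefoil
$\Lambda\subset S^4$. Let $\Pi=\pi_1(S^4\sm\Lambda)$, with meridian $\mu$. By
Lemma \ref{lem:spun} there are $p_1,\dots,p_n\in\Pi$ such that
$\mu,p_1,\dots,p_n$ freely generate a free subgroup.

First form the connected sum of pairs
\[ (M_3,G_3)=(M_2,G_2)\;\#\;(S^4,\Lambda), \]
and put the basepoint next to $G_3$, on the sphere where the sum is taken.
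Choose based loops $t_1,\dots,t_n$ in $M_2\sm(W\cup G_2)$ which form, in
$M_2\sm W$, the standard wedge of circles running over the $S^1\times S^3$
summands. Put
\[ s_i=p_i\,t_i\,p_i^{-1}\in\pi_1(M_3\sm G_3). \]

Take a small ball at the basepoint meeting $G_3$ in a trivial disk. Attach $n$
1-handles to it which follow the loops $s_i$ and miss $W\cup G_3$. Call the
result $H\subset M_3$. In a second copy of $(S^4,\Lambda)$, build $H'$ in the
same way from the loops $p_i$. Each of the pairs $(H,H\cap G_3)$ and
$(H',H'\cap\Lambda)$ is a copy of $\natural^n(S^1\times B^3)$ with a trivial
disk in its 0-handle. Remove their interiors, and glue the remainders by an
orientation-reversing diffeomorphism of the boundary pairs. Let $F$ be the
resulting surface. It is connected and orientable, and has the genus of $G_2$.

\begin{lem}\label{lem:back}
The resulting 4-manifold is $X$, with $W$ in its original position.
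\end{lem}

\begin{proof}
The loops $p_i$ lie in a ball in $M_3\sm W$, so $s_i$ is homotopic to $t_i$ in
$M_3\sm W$. Homotopic embeddings of a graph in a 4-manifold are isotopic. Hence
$M_3\sm\operatorname{int}H$ is the interior connected sum of $X$ with
$\natural^n(S^1\times B^3)$, taken away from $W$. Every diffeomorphism of the
boundary of $\natural^n(S^1\times B^3)$ extends over it \cite{LP}. So gluing
this handlebody to $S^4\sm\operatorname{int}H'$ gives $S^4$, whatever the
gluing map, and our manifold is $X\#S^4$.
\end{proof}

\subsection{The surfaces}\label{ssec:surfaces}

Now take $W\subset D$ from \S\ref{ssec:twist}, and embed the ball $D$ in $X$.
Build $F\subset X\sm W$ as above, of any sufficiently large genus. For each even
$k\geq2$ let $X_k=(X\sm W)\cup W_k$. It still contains $F$. Lemma
\ref{lem:standard} gives a diffeomorphism $\psi_k\colon X_k\to X$ which is the
identity outside $D$. Our surfaces are
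\[ F_k=\psi_k(F)\subset X . \]

\begin{prop}\label{prop:top}
Each $F_k$ is topologically ambiently isotopic to $F$.
\end{prop}

\begin{proof}
Lemma \ref{lem:homeo} gives a homeomorphism $h_k\colon X\to X_k$ which is the
identity outside $W$. Then $\psi_kh_k$ is a homeomorphism of $X$ which takes
$F$ to $F_k$ and is supported in the ball $D$. By the Alexander trick it is
isotopic to the identity.
\end{proof}

\section{Checking the universal covers}\label{sec:checking}

\subsection{Gluing along walls}

In this subsection and the next, $W\subset X$ is again a regular neighbourhood
of any finite connected 2-complex. Let $W'$ be a smooth manifold with the same
boundary as $W$, and homeomorphic to $W$ rel boundary. Fix a closed oriented
surface $T$ in the interior of $W'$, and a component $\wt T$ of its preimage in
$\wt{W'}$. We need a version of Theorem \ref{thm:isolate} that keeps track of
intersections with $\wt T$.

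\begin{defn}
A \emph{model} is a pair $(U,\Theta)$, where $U$ is a connected sum of finitely
many copies of $\wt{W'}$, and $\Theta$ is the union of the copies of $\wt T$ in
some of the summands, possibly none.

Let $Y$ be a 4-manifold, and let $\Theta_Y$ be a properly embedded oriented
surface in its interior, possibly empty. A compact set in the interior of $Y$
is \emph{modelled} if it has a neighbourhood $N$ with an embedding $e$ in a
model, such that
\[ \alpha\cdot\Theta_Y=e_*\alpha\cdot\Theta\qquad\text{for all }\alpha\in H_2(N). \]
We say $(Y,\Theta_Y)$ is modelled if every such compact set is.
\end{defn}

If $(Y,\Theta_Y)$ is modelled then so is $(Y,\emptyset)$. If the interior of
$Y$ embeds in $\R^4$, then $(Y,\emptyset)$ is modelled.

Suppose a connected 4-manifold $E$ is made from finitely many compact connected
\emph{pieces}, by gluing together in pairs some disjoint compact connected
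3-dimensional submanifolds of their boundaries. We call these submanifolds
\emph{walls}. Suppose also that each wall is $\pi_1$-injective in the pieces on
both of its sides. Then $E$ is a graph of spaces in the sense of \cite{SW}. So
each piece is $\pi_1$-injective in $E$, and $\wt E$ is a tree of copies of the
universal covers of the pieces, glued along copies of the universal covers of
the walls. If the groups of all the pieces and walls have finite classifying
spaces, then so does $\pi_1(E)$.

\begin{lem}\label{lem:walls}
In this situation, suppose $\Theta_E\subset\wt E$ lies in the interior of one
lifted piece, and that every lifted piece is modelled with respect to its
intersection with $\Theta_E$. Let $C$ be a compact set in the interior of
$\wt E$ which meets each lifted wall within the interior of a 3-ball in that
wall. Then $C$ is modelled.
\end{lem}

\begin{proof}
The set $C$ lies in the pieces of a finite subtree. Choose a 3-ball as in the
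hypothesis for each edge of the subtree. For each vertex $v$, choose a compact
connected 4-dimensional submanifold $N_v$ of the corresponding piece, which
contains a neighbourhood of that part of $C$ and meets the boundary of the
piece in just the chosen balls. The union $N$ of the $N_v$ is a neighbourhood
of $C$. It is their boundary connected sum, so $H_2(N)=\bigoplus_vH_2(N_v)$.

Push $N_v$ into the interior of its piece, and embed it in the interior of a
model $U_v$. Next to each of the chosen 3-balls, just outside $N_v$, there is a
small 4-ball in $U_v$. Forming the connected sum of the $U_v$ along these
4-balls gives a model containing $N$. The intersection numbers are correct on
each $H_2(N_v)$, and hence on $H_2(N)$.
\end{proof}

To apply this we use a theorem of Waldhausen \cite[Theorem 8.1]{Wa}. If a
compact orientable irreducible 3-manifold has nonempty boundary, then its
universal cover is a 3-ball with a closed subset of the boundary removed. In
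particular the interior of the cover is $\R^3$. When all the walls are of this
kind, every compact $C$ satisfies the hypothesis of Lemma \ref{lem:walls}, and
so $(\wt E,\Theta_E)$ is modelled.

\subsection{The cover of the complement}

Write $K^{(j)}$ for the $j$-skeleton of $K$. Let $L$ be $K^{(2)}$ with the
marked points removed, and let $L^+$ be $K^{(3)}$ with the tangles removed.

\begin{lem}\label{lem:inject}
\begin{enumerate}
\item For each simplex $\sigma$ of dimension 3 or 4, the space $L\cap\sigma$ is
homotopy equivalent to a graph, and is $\pi_1$-injective in $L$.
\item For each 4-simplex $\rho$, the link complement $\bd\rho\sm\ell_\rho$ is
irreducible, and is $\pi_1$-injective in $L^+$.
\end{enumerate}
\end{lem}

\begin{proof}
A twice-punctured triangle deformation retracts to the union of its boundary
with one arc. So $L$ deformation retracts to a complex $L'$ whose only 2-cells
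are the triangles of $P$, and $L\cap\sigma$ retracts to $L'\cap\sigma$.
Collapsing $P$ to a point turns $L'$ into a graph. As $\sigma\cap P$ is empty
or a single face, this collapse restricts to a homotopy equivalence from
$L'\cap\sigma$ onto a connected subgraph. Connected subgraphs are
$\pi_1$-injective, and this proves (1).

For a tetrahedron $\tau$, the space $L\cap\tau$ is the punctured sphere
$\bd\tau\sm\beta_\tau$. The exterior of $\beta_\tau$ has incompressible
boundary, and the loops around the punctures are essential in that boundary,
being meridians. So the punctured sphere is also $\pi_1$-injective in
$\tau\sm\beta_\tau$. Tangle complements are thus always attached along subgroups
which inject on both sides.

In particular, $\bd\rho\sm\ell_\rho$ is made from $L\cap\rho$ by attaching five
tangle complements in this way. All the spaces involved are aspherical, so
$\bd\rho\sm\ell_\rho$ is aspherical. Hence the link is not split, and its
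complement is irreducible. Moreover $\pi_1(L\cap\rho)$ injects in
$\pi_1(\bd\rho\sm\ell_\rho)$, and it injects in $\pi_1(L)$ by (1). The link
group therefore injects in the amalgamated product
\[ \pi_1\big(L\cup(\bd\rho\sm\ell_\rho)\big)
 =\pi_1(L)*_{\pi_1(L\cap\rho)}\pi_1(\bd\rho\sm\ell_\rho). \]
Attaching the remaining tangle complements is a sequence of further
amalgamations along injective subgroups. This proves (2).
\end{proof}

\begin{prop}\label{prop:isolate}
Let $X'=(X\sm W)\cup W'$, and let $Y$ be the universal cover of $X'\sm F$.
\begin{enumerate}
\item The map $\pi_1(W')\to\pi_1(X'\sm F)$ is injective. We may therefore fix
an inclusion $\wt T\subset\wt{W'}\subset Y$.
\item If $\pi_1(W')$ has a finite classifying space, so does $\pi_1(X'\sm F)$.
\item Every closed surface in $(Y,\wt T)$ is modelled.
\end{enumerate}
\end{prop}

\begin{proof}
Replace $W$ by $W'$ in each $M_j$, and let $E_j$ be the exterior of $G_j$. The
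replacement changes nothing up to a homeomorphism supported in $W$, so it has
no effect on $\pi_1$-injectivity of walls. We build the exterior of $F$ from
$W'$ in five steps, each a gluing along $\pi_1$-injective walls. The groups of
all the walls and all the added pieces will have finite classifying spaces, so
(1) and (2) will follow. In the first four steps the walls are irreducible with
nonempty boundary, and the interiors of the universal covers of the added
pieces embed in $\R^4$. By Lemma \ref{lem:walls} and induction, the universal
cover is modelled after each of those steps.

\emph{Step 1: handles of index at most 2.}
Let $E_*$ be the part of $E_0$ lying in these handles. A 2-handle outside $W$
contributes the product of a pair of pants with $D^2$. This is a collar on its
attaching region, together with one 1-handle. So $E_*$ is obtained from $W'$ by
adding 0- and 1-handles. The walls are 3-balls and the added pieces are
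4-balls.

\emph{Step 2: the 3-handles.}
We get $E_0$ from $E_*$ by attaching the product of each tangle exterior with
$D^1$. The walls are the products of the punctured spheres with $D^1$. Since
$E_*\simeq L$, they are injective on both sides, by Lemma \ref{lem:inject} and
its proof. The universal cover of each added piece has interior $\R^3\times\R$.

\emph{Step 3: pairing the boundary spheres.}
We get $E_1$ by gluing $E_0$ to itself along the exteriors of the links
$\ell_\rho$. Since $E_0\simeq L^+$, these walls are injective and irreducible
by Lemma \ref{lem:inject}(2).

\emph{Step 4: connected sums.}
We get $E_2$ by gluing $E_1$ to itself, and then $E_3$ by attaching the exterior
of $\Lambda$. The walls are solid tori whose cores are meridians. Every
component of $G_1$ passes through some tangle. Its meridian has infinite order
in the group of that tangle, and hence in $\pi_1(E_1)$. So the walls are
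injective. By Lemma \ref{lem:spun}, the added piece has the trefoil group, and
its universal cover embeds in $\R^4$.

Thus $(\wt E_3,\wt T)$ is modelled, and
$\pi_1(E_3)=\pi_1(E_2)*_{\langle\mu\rangle}\Pi$.

\emph{Step 5: removing the extra handles.}
The exterior of $F$ has two pieces. One is $E_3$ with $H$ removed, and the other
is the exterior of $\Lambda$ with $H'$ removed. In each case we have removed
only part of a boundary collar and the neighbourhoods of $n$ arcs, so the
fundamental group is unchanged. The universal covers of the pieces are
therefore subsets of modelled manifolds, and so are modelled.

The wall is $(S^1\times D^2)\#n(S^1\times S^2)$. Its group is free of rank
$n+1$. On one side a free basis maps to $\mu,p_1,\dots,p_n$, so the wall is
injective there. On the other side a free basis maps to $\mu,s_1,\dots,s_n$.
A reduced word in these elements, other than a power of $\mu$, has the form
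\[ \mu^{m_0}s_{i_1}^{r_1}\mu^{m_1}\cdots s_{i_l}^{r_l}\mu^{m_l}, \]
where $l\ge1$, every $r_j\ne0$, and $m_j\neq0$ whenever $0<j<l$ and
$i_j=i_{j+1}$. This word equals
\[ (\mu^{m_0}p_{i_1})\;t_{i_1}^{r_1}\;(p_{i_1}^{-1}\mu^{m_1}p_{i_2})\;
   t_{i_2}^{r_2}\cdots t_{i_l}^{r_l}\;(p_{i_l}^{-1}\mu^{m_l}). \]
The bracketed terms lie in $\Pi\sm\langle\mu\rangle$, by the choice of the
$p_i$. The other terms lie in $\pi_1(E_2)\sm\langle\mu\rangle$, because they
survive in $\pi_1(M_2)$ while $\mu$ dies there. By the normal form theorem for
amalgamated products the word is nontrivial. So the wall is injective on this
side too.

This wall is reducible, so we must check the hypothesis of Lemma
\ref{lem:walls} directly. Its universal cover is a tree of punctured copies of
$\R\times D^2$, glued along spheres. Any compact subset of the interior lies in
a copy of $S^3$ with finitely many balls removed. After a small isotopy, a
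closed surface in $Y$ meets each lifted wall in a link. Join up the boundary
spheres by a tree of unknotted arcs, perturbed to miss the link. The complement
of a neighbourhood of the arcs is a 3-ball containing the link. Lemma
\ref{lem:walls} now gives (3).
\end{proof}

Taking $W'=W$, and recalling Lemma \ref{lem:back} and the choice of genus in
\S\ref{ssec:closing}, we have proved Theorem \ref{thm:isolate}.

\subsection{A genus bound in the models}

From now on $W$ is the manifold of \S\ref{ssec:twist}, $W'=W_k$ for an even
$k\ge2$, and $T$ is the core of $V$.

We use the following standard facts. Attach 2-handles to $B^4$ along a
Legendrian link, each with framing $\tb-1$. We'll call the result a
\emph{Legendrian trace}. It is a Stein domain, and its first Chern class takes
on each handle the rotation number of the attaching circle
\cite[Proposition 2.3]{Go1}. A closed connected oriented surface $\Sigma$ in a
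Stein domain, if it is nonzero in homology, satisfies the adjunction inequality
\begin{equation}\label{eq:adj}
2g(\Sigma)-2\;\ge\;\Sigma\cdot\Sigma+|\langle c_1,[\Sigma]\rangle|.
\end{equation}
See \cite{AM,LM} and \cite[Theorem 11.4.7]{GS}.

Let's describe $\wt W_k$. The ball $B$ kills the $x$ circle, so
$\pi_1(V\cup B)\cong\Z$ is generated by the $y$ circle. The universal cover of
$V\cup B$ is
\[ (S^1\times\R\times D^2)\;\cup\;\bigcup_{i\in\Z}B_i , \]
where the ball $B_i$ is attached along $a_i=\{y=i,\theta=0\}$. We call this a
\emph{block}. Its boundary contains the circles $c_y$ of \eqref{eq:c}, for all
$y\in\Z\pm\frac13$. Both ends of $R$ are nullhomotopic in $V\cup B$, so
$\pi_1(W_k)$ is free of rank two, and $\wt W_k$ is a tree of blocks joined by
lifts of $R$. The surface $\wt T$ is the cylinder $S^1\times\R\times\{0\}$ in
one block.

\begin{lem}\label{lem:dual}
Some class in $H_2(\wt W_k)$ has intersection number $\pm1$ with $\wt T$.
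\end{lem}

\begin{proof}
Take the core annulus of a lift of $R$ with one end in the block containing
$\wt T$. Its ends lie in two different blocks, and we can cap them off there
because blocks are simply connected. The circle $c_y$ links $\wt T$ once, so
one cap meets $\wt T$ algebraically once. The other cap misses it.
\end{proof}

\begin{lem}\label{lem:stein}
Every compact submanifold $C$ of the interior of $\wt W_k$ lies in a compact
submanifold $Z$ which is a Legendrian trace in two ways, with Chern classes
$c_1^+$ and $c_1^-$ satisfying
\[ \langle c_1^+-c_1^-,\alpha\rangle=4k\,(\alpha\cdot\wt T) \]
for every $\alpha$ in the image of $H_2(C)$.
\end{lem}

\begin{proof}
Choose a finite subtree of blocks which, with the lifts of $R$ joining them,
contains $C$ and $\wt T$. Choose an integer $r$ so large that, in each of these
blocks, $C$ and the ends of those lifts of $R$ involve only levels $|y|<r-1$.
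Truncate each block to
\[ V_r\cup\bigcup_{|i|\le r}B_i,\qquad
   V_r=S^1\times[-r-\tfrac16,\,r+\tfrac16]\times D^2\cong S^1\times B^3 . \]
Let $Z$ be the union of the truncated blocks and the lifts of $R$ between them.

Consider one block. The top ball $B_r$ is glued to $V_r\cong S^1\times B^3$
along $S^1\times d$, for a disk $d\subset S^2$. So $V_r\cup B_r$ is again a
4-ball. In its boundary, $S^1\times(S^2\sm d)$ is a Seifert-framed
neighbourhood of $J$. The circles of constant $y\le r-\frac13$ on the side of
$B^3$ are concentric in the disk $S^2\sm d$, so they give parallel tori around
$J$. Each remaining attaching circle in the block lies on its own torus, and is
framed by that torus. The $a_i$ are Seifert longitudes. The $c_y$ wind $k$
times longitudinally and once meridionally, so they have slope $\pm1/k$.

We make all these circles Legendrian at once. Inside a standard neighbourhood
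of a Legendrian knot there are boundary-parallel convex tori, with two dividing
curves, of every rational slope less than $\tb$. Such a torus can be put in
standard form, with Legendrian divides parallel to the dividing curves and with
Legendrian rulings of any other slope
\cite[\S3.2.1 and Proposition 4.16]{Ho}. The contact framing of a divide is the
torus framing. The contact framing of a ruling is the torus framing minus half
its number of intersections with the dividing set.

Since $\pm1/k<3=\tb(J)$, we can take the divides parallel to $c_y$ and the
rulings parallel to $a_i$. A convex torus has an invariant product
neighbourhood, which supplies as many parallel copies as we need. The slopes of
$a_i$ and $c_y$ have intersection number one, so each ruling meets the dividing
set twice. We obtain a Legendrian link in which
\[ \tb(c_y)=\text{the framing of }c_y,\qquad \tb(a_i)=-1, \]
while $a_i$ has framing $0$. In each of the other balls $B_i$, use the
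Legendrian $J$ with $\tb=3$. It also has framing $0$.

Now $Z$ is a tree of 4-balls glued along solid tori, the lifts of $R$ being
just collars on solid tori. By Lemma \ref{lem:balls} it is $B^4$ with one
2-handle for each gluing, attached along a Legendrian link. There are two kinds
of handle.
\begin{itemize}
\item Gluing $c_y$ to a circle $c_{y'}$ in another block gives a handle whose
framing is $\tb(c_y)+\tb(c_{y'})=\tb(c_y\#c_{y'})-1$.
\item Gluing $a_i$ to $J$ gives a handle with framing $0$, along a knot with
$\tb=-1+3+1=3$.
\end{itemize}
Stabilizing each knot of the second kind twice makes $Z$ a Legendrian trace.
Orient these knots by the $x$ direction. In the block containing $\wt T$, make
the stabilizations either all positive or all negative, and make any fixed
choice in the other blocks. The two Chern classes then differ by $4$ on each
$a_i$ handle of this block, and agree on all the other handles.

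Represent $\alpha$ by a cycle in $C$. Its part in the $V_r$ which meets
$\wt T$ has boundary $\sum n_ia_i+\sum m_yc_y$, where the $n_i$ and $m_y$ are
the multiplicities of $\alpha$ on the corresponding handles. There is no $a_r$
term, as $C$ misses $B_r$. This boundary vanishes in $H_1(V_r)\cong\Z$, so
$\sum n_i=k\sum m_y$. Projecting to the $D^2$ factor shows that
$\alpha\cdot\wt T=\pm\sum m_y$, with a sign independent of $\alpha$. The two
Chern classes therefore differ on $\alpha$ by
$4\sum n_i=\pm4k(\alpha\cdot\wt T)$. Label them so that the sign is positive.
\end{proof}

\begin{prop}\label{prop:bound}
Let $\Sigma$ be a closed connected oriented surface in a model $(U,\Theta)$
built from $\wt W_k$. If $\Sigma\cdot\Theta\neq0$, then
\[ 2g(\Sigma)-2\;\ge\;\Sigma\cdot\Sigma+2k . \]
\end{prop}

\begin{proof}
In each summand of $U$, apply Lemma \ref{lem:stein} to a compact submanifold
containing that part of $\Sigma$ and the balls used for the connected sums.
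Then $\Sigma\subset Z_1\#\cdots\#Z_m$. Choose $m-1$ arcs running through the
necks and joining up the boundaries of the $Z_j$. By general position they miss
$\Sigma$. Removing their neighbourhoods puts $\Sigma$ in the boundary connected
sum $Z_1\natural\cdots\natural Z_m$. This is a Legendrian trace, on the split
union of the links.

Use the two structures of Lemma \ref{lem:stein} in the summands which
contribute to $\Theta$, and a single fixed structure in the others. We get two
Stein structures whose Chern classes differ on $\Sigma$ by
$4k(\Sigma\cdot\Theta)$. So $\Sigma$ is nonzero in homology, and one of the two
classes has absolute value at least $2k$ on it. Apply \eqref{eq:adj}.
\end{proof}

\begin{rem}
Compare the untwisted manifold $\wt W$, which is homeomorphic to $\wt W_k$.
There the sphere $S$ has a lift of self-intersection zero meeting $\wt T$ once.
The proof of Lemma \ref{lem:stein} fails for $k=0$ because $c_y$ is then a
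meridian, which cannot be a dividing slope.
\end{rem}

\subsection{Telling the surfaces apart}

For a connected 4-manifold $Y$, let $m(Y)\le\infty$ be the least $m$ such that
$H_2(Y;\Z)$ is generated by smoothly embedded closed connected oriented
surfaces $\Sigma$ with
\[ 2g(\Sigma)+|\Sigma\cdot\Sigma|\le m . \]
This is invariant under all diffeomorphisms, including those reversing
orientation. Let $Y_k$ be the universal cover of $X\sm F_k\cong X_k\sm F$.

\begin{prop}\label{prop:m}
For every even $k\geq 2$ we have $2k+2\le m(Y_k)<\infty$.
\end{prop}

\begin{proof}
Let $\pi=\pi_1(X_k\sm F)$. Since $\pi_1(W_k)$ is free of finite rank, $\pi$ has
a finite classifying space by Proposition \ref{prop:isolate}(2). The exterior
of $F$ is compact, so the cellular chain groups of its universal cover are
finitely generated free $\Z[\pi]$-modules, and
\[ C_2\to C_1\to C_0\to\Z\to0 \]
is exact. It follows that the kernel of $C_2\to C_1$ is finitely generated
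\cite[VIII.4.3]{Br}, and hence so is the $\Z[\pi]$-module $H_2(Y_k)$. Represent
a finite set of generators by connected embedded surfaces. Their translates
generate $H_2(Y_k)$ as an abelian group, and have the same genera and
self-intersections. So $m(Y_k)$ is finite.

By Proposition \ref{prop:isolate}(1) and Lemma \ref{lem:dual}, intersection
with $\wt T$ is a nonzero homomorphism on $H_2(Y_k)$. So any generating set of
surfaces includes one, $\Sigma$, with $\Sigma\cdot\wt T\ne0$. By Proposition
\ref{prop:isolate}(3), a neighbourhood of $\Sigma$ embeds in a model with
$\Sigma\cdot\Theta\neq0$. The embedding preserves genus and self-intersection.
Proposition \ref{prop:bound} now gives
\[ 2g(\Sigma)+|\Sigma\cdot\Sigma|\;\ge\;2g(\Sigma)-\Sigma\cdot\Sigma\;\ge\;2k+2.
\qedhere \]
\end{proof}

The numbers $m(Y_k)$ are finite and unbounded, so infinitely many of them are
distinct. The corresponding surfaces $F_k$ have complements with pairwise
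nondiffeomorphic universal covers, and so no two are smoothly isotopic. They
are all topologically isotopic, by Proposition \ref{prop:top}. This proves
Theorems \ref{thm:sphere} and \ref{thm:any}.

\section{Loose ends}\label{sec:ends}

\subsection{What Khovanov homology sees}
In $S^4$, regard each $F_k$ as a cobordism from the empty link to itself. The
surfaces are connected and have the same genus, so their Khovanov--Jacobsson
numbers agree \cite{Ra,Ta}. Those numbers therefore miss infinitely many smooth
isotopy classes within a single topological one. For another insensitivity of
the cobordism maps, to rim surgery, see \cite{RZ}.

Our proof does not use Khovanov homology. Gauge theory enters at one point, the
inequality \eqref{eq:adj}, and we need that only for Legendrian traces.

\subsection{What we have not done}\label{ssec:limits}
The genus of $F$ depends on the size of a triangulation containing $P$, and we
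have not estimated it. The method gives no exotic 2-spheres or tori. It does
not touch the smooth unknotting conjecture either, which concerns surfaces with
knot group $\Z$. Our knot groups contain $\pi_1(W)$, which is free of rank two,
and they have to be large for the walls in Proposition \ref{prop:isolate} to be
$\pi_1$-injective. Finally, Proposition \ref{prop:m} separates an infinite
subsequence of the $F_k$. We have not shown that all of them are distinct.

\appendix
\section{Routine details}

\subsection{The spun trefoil}

\begin{lem}\label{lem:spun}
Let $\Lambda\subset S^4$ be the spun trefoil. Its group $\Pi$ is the trefoil
group, and the universal cover of its exterior embeds in $\R^4$. For a meridian
$\mu$ and any $n$, there are $p_1,\dots,p_n\in\Pi$ such that
$\mu,p_1,\dots,p_n$ freely generate a free subgroup.
\end{lem}

\begin{proof}
Let $N$ be the exterior of the trefoil, and $A\subset\bd N$ a meridional
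annulus. The exterior of $\Lambda$ is $(S^1\times N)\cup(D^2\times A)$, so
$\Pi=\pi_1(N)$. The universal cover is $(S^1\times\wt N)\cup(D^2\times\hat A)$,
where $\hat A\subset\bd\wt N$ is the preimage of $A$. By Waldhausen's theorem
$\wt N\subset B^3$ with $\bd\wt N\subset S^2$. So the cover is a proper subset
of $(S^1\times B^3)\cup(D^2\times S^2)=S^4$.

The trefoil group is the three-strand braid group, with $\mu=\sigma_1$. Put
$w=\sigma_2^{-4}$. The standard homomorphism to $SL_2(\Z)$ sends $\mu$ and $w$
to
\[ \begin{pmatrix}1&1\\0&1\end{pmatrix}\quad\text{and}\quad
   \begin{pmatrix}1&0\\4&1\end{pmatrix}. \]
Conjugating by a diagonal matrix makes both off-diagonal entries $2$, and this
is Sanov's free pair. So $\mu$ and $w$ generate a free group of rank two. Take
$p_i=w^i\mu w^{-i}$.
\end{proof}

\subsection{Gluing balls along solid tori}

\begin{lem}\label{lem:balls}
Take a 4-ball for each vertex of a finite tree, with a Legendrian link in its
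boundary having one component for each incident edge. For each edge, glue
together neighbourhoods of the two corresponding components $c,c'$, matching
framings $f,f'$. The result is $B^4$ with one 2-handle for each edge, attached
along a Legendrian link. The handle for this edge has framing $f+f'$, and its
attaching circle has $\tb=\tb(c)+\tb(c')+1$.
\end{lem}

\begin{proof}
Split each solid torus into two 3-balls, one of them a neighbourhood of a short
arc of the core. Gluing along the short ones forms the boundary connected sum
of the 4-balls, which is a 4-ball. The remaining arcs of $c$ and $c'$ join up
to form $c\#c'$ in its boundary. Identifying the neighbourhoods of those two
arcs is the same as attaching a 2-handle along $c\#c'$. The generator for this
handle is the union of Seifert surfaces for $c$ and $c'$, pushed into their
balls. Its self-intersection is $f+f'$, so that is the framing.

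The connected sums can be made Legendrian, with either relative orientation,
without changing the other components. Each adds the Thurston--Bennequin
numbers and then adds one \cite{EH}.
\end{proof}

\begin{thebibliography}{DHHRS}

\bibitem[AM]{AM} S.~Akbulut and R.~Matveyev, \emph{Exotic structures and
adjunction inequality}, Turkish J. Math. 21 (1997).

\bibitem[AP]{AP} A.~Akhmedov and B.~D.~Park, \emph{Homotopy four-spheres,
projective planes, and circle surgery}, arXiv:2612.08655.

\bibitem[AY]{AY} S.~Akbulut and K.~Yasui, \emph{Infinitely many small exotic
Stein fillings}, J. Symplectic Geom. 12 (2014).

\bibitem[BN]{BN} D.~Bar-Natan, \emph{Khovanov's homology for tangles and
cobordisms}, Geom. Topol. 9 (2005).

\bibitem[Br]{Br} K.~S.~Brown, \emph{Cohomology of groups}, Graduate Texts in
Math. 87, Springer, 1982.

\bibitem[CMW]{CMW} D.~Clark, S.~Morrison and K.~Walker, \emph{Fixing the
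functoriality of Khovanov homology}, Geom. Topol. 13 (2009);
arXiv:math/0701339.

\bibitem[Da]{Da} M.~W.~Davis, \emph{Groups generated by reflections and
aspherical manifolds not covered by Euclidean space}, Ann. of Math. 117 (1983).

\bibitem[DHHRS]{DHHRS} M.~Davis, K.~Hayden, J.~Huang, D.~Ruberman and
N.~Sunukjian, \emph{Exotic aspherical 4-manifolds}, arXiv:2411.19400.

\bibitem[DJ]{DJ} M.~W.~Davis and T.~Januszkiewicz, \emph{Hyperbolization of
polyhedra}, J. Differential Geom. 34 (1991).

\bibitem[EH]{EH} J.~Etnyre and K.~Honda, \emph{On connected sums and Legendrian
knots}, Adv. Math. 179 (2003).

\bibitem[FKV]{FKV} S.~Finashin, M.~Kreck and O.~Viro, \emph{Non-diffeomorphic
but homeomorphic knottings of surfaces in the 4-sphere}, Lecture Notes in
Math. 1346, Springer, 1988.

\bibitem[FQ]{FQ} M.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds},
Princeton Univ. Press, 1990.

\bibitem[FS]{FS} R.~Fintushel and R.~Stern, \emph{Surfaces in 4-manifolds},
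Math. Res. Lett. 4 (1997).

\bibitem[Go1]{Go1} R.~Gompf, \emph{Handlebody construction of Stein surfaces},
Ann. of Math. 148 (1998).

\bibitem[Go2]{Go2} R.~Gompf, \emph{Minimal genera of open 4-manifolds}, Geom.
Topol. 21 (2017).

\bibitem[GS]{GS} R.~Gompf and A.~Stipsicz, \emph{4-manifolds and Kirby
calculus}, Graduate Studies in Math. 20, Amer. Math. Soc., 1999.

\bibitem[Ha]{Ha} K.~Hayden, \emph{Exotically knotted disks and complex curves},
arXiv:2003.13681.

\bibitem[Ho]{Ho} K.~Honda, \emph{On the classification of tight contact
structures I}, Geom. Topol. 4 (2000).

\bibitem[HoS]{HoS} N.~Hoffman and N.~Sunukjian, \emph{Null-homologous exotic
surfaces in 4-manifolds}, Algebr. Geom. Topol. 20 (2020).

\bibitem[HS]{HS} K.~Hayden and I.~Sundberg, \emph{Khovanov homology and exotic
surfaces in the 4-ball}, J. Reine Angew. Math. 809 (2024).

\bibitem[IP]{IP} M.~Iori and R.~Piergallini, \emph{4-manifolds as covers of the
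4-sphere branched over non-singular surfaces}, Geom. Topol. 6 (2002).

\bibitem[Iw]{Iw} Z.~Iwase, \emph{Dehn-surgery along a torus $T^2$-knot},
Pacific J. Math. 133 (1988).

\bibitem[Ja]{Ja} M.~Jacobsson, \emph{An invariant of link cobordisms from
Khovanov homology}, Algebr. Geom. Topol. 4 (2004).

\bibitem[JMZ]{JMZ} A.~Juh\'asz, M.~Miller and I.~Zemke, \emph{Transverse
invariants and exotic surfaces in the 4-ball}, Geom. Topol. 25 (2021).

\bibitem[Kh]{Kh} M.~Khovanov, \emph{A categorification of the Jones
polynomial}, Duke Math. J. 101 (2000).

\bibitem[LM]{LM} P.~Lisca and G.~Mati\'c, \emph{Stein 4-manifolds with boundary
and contact structures}, Topology Appl. 88 (1998).

\bibitem[LP]{LP} F.~Laudenbach and V.~Po\'enaru, \emph{A note on 4-dimensional
handlebodies}, Bull. Soc. Math. France 100 (1972).

\bibitem[Mi]{Mi} J.~Miyazawa, \emph{A gauge theoretic invariant of embedded
surfaces in 4-manifolds and exotic $P^2$-knots}, arXiv:2312.02041.

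\bibitem[Mo]{Mo} J.~M.~Montesinos, \emph{On twins in the four-sphere I}, Quart.
J. Math. Oxford 34 (1983).

\bibitem[My]{My} R.~Myers, \emph{Excellent 1-manifolds in compact 3-manifolds},
Topology Appl. 49 (1993).

\bibitem[Ra]{Ra} J.~Rasmussen, \emph{Khovanov's invariant for closed surfaces},
arXiv:math/0502527.

\bibitem[Ru]{Ru} L.~Rudolph, \emph{An obstruction to sliceness via contact
geometry and ``classical'' gauge theory}, Invent. Math. 119 (1995).

\bibitem[RZ]{RZ} Q.~Ren and F.-R.~Zhan, \emph{Insensitivity of Khovanov
homology under rim surgery}, arXiv:2607.25302.

\bibitem[SW]{SW} P.~Scott and T.~Wall, \emph{Topological methods in group
theory}, London Math. Soc. Lecture Note Ser. 36, 1979.

\bibitem[Ta]{Ta} K.~Tanaka, \emph{Khovanov--Jacobsson numbers and invariants of
surface-knots derived from Bar-Natan's theory}, Proc. Amer. Math. Soc. 134
(2006).

\bibitem[Wa]{Wa} F.~Waldhausen, \emph{On irreducible 3-manifolds which are
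sufficiently large}, Ann. of Math. 87 (1968).

\bibitem[Ya]{Ya} K.~Yasui, \emph{Nuclei and exotic 4-manifolds},
arXiv:1111.0620.

\end{thebibliography}

\end{document}
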